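\documentclass[10pt,a4paper]{article}
\usepackage{a4wide,times,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\G}[2]{G_{#1,#2}}
\newcommand{\Greg}{G^{\mathrm{reg}}_{n,d}}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\theenumi}{(\roman{enumi})}
\renewcommand{\labelenumi}{\theenumi}

\title{Fluctuations of stable sets and cuts in sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fluctuations in random graphs of bounded average degree. For every fixed $d>0$, we prove that the logarithm of the number of stable sets of $\G{n}{d/n}$ is asymptotically normal, with variance linear in $n$. For a wide class of continuous random weights, we prove the same for the maximum weight of a stable set, the maximum weight of a $k$-cut and the ground state energy of the diluted spin glass. There is no restriction on $d$, so these results cover the range in which correlation decay fails.

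In random regular graphs, fluctuations of order $\sqrt n$ cannot occur. We show that every graph parameter that changes by at most one when an edge is added has variance $O(n/\log n)$. This applies to the stability number, the $t$-component stability number, the maximum cut and the minimum bisection.
\end{abstract}

\section{Introduction}\label{sec:intro}

A vertex subset of a graph $G$ is a {\it $t$-component set} if it induces no component with more than $t$ vertices. The largest order of such a set is the {\it $t$-component stability number} $\alpha_c^t(G)$. The case $t=1$ gives stable sets and the stability number $\alpha(G)$. Each $\alpha_c^t$ is a {\it Lipschitz parameter}: it is invariant under isomorphism, and adding an edge changes it by at most $1$.

We write $\G{n}{p}$ for the binomial random graph on $[n]=\{1,\dots,n\}$ and $\Greg$ for a uniformly random $d$-regular graph on $[n]$, where $dn$ is even. Throughout, $d$ is fixed and $n\to\infty$, and a.a.s.\ means with probability tending to $1$. The numbers of vertices and edges of $H$ are $v(H)$ and $e(H)$.

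For fixed $p$, the stability number of $\G{n}{p}$ hardly fluctuates. Matula~\cite{Mat72} and Bollob\'as and Erd\H{o}s~\cite{BoEr76} confined it to two values. Broutin and Kang~\cite{BrKa14} confined $\alpha_c^t(\G{n}{p})$ to an interval of bounded length for slowly growing $t$, and gave first-order bounds for $p\to0$. For recent developments in the dense case, see~\cite{AkKo26,BMM26}. When $p=d/n$, Frieze~\cite{Fri90} estimated $\alpha(\G{n}{p})/n$ for large $d$, and Bayati, Gamarnik and Tetali~\cite{BGT13} proved that it converges for every $d$. About the fluctuations, standard martingale estimates give the following, cf.~\cite{JLR00,Wor99}.

\begin{proposition}\label{prop:basic}
Every Lipschitz parameter has variance $O(n)$ in $\G{n}{d/n}$ and in $\Greg$.
\end{proposition}

Two questions follow. Are the fluctuations in $\G{n}{d/n}$ Gaussian? And is the order $\sqrt n$ ever attained in $\Greg$?

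The central limit theorems known to us rest on some local description of the solutions. For the matching number, work begun by Pittel~\cite{Pit90} was extended to every $d$ by Glasgow, Kwan, Sah and Sawhney~\cite{GKSS25}, using the Karp--Sipser algorithm. Cao~\cite{Cao21} treated weighted problems that satisfy a form of correlation decay. Guerra and Toninelli~\cite{GuTo04} treated the diluted spin glass at high temperature, and Chatterjee {\it et al.}~\cite{CCM24} the number of solutions of random $2$-SAT. Stable sets have no such description in general. With exponential weights, correlation decay fails for $d>2e$~\cite{GNS06}, and for large $d$ the large stable sets split into many distant clusters~\cite{CoEf15}. Parisi and Rizzo~\cite{PaRi10} nevertheless predicted that low-temperature fluctuations are Gaussian when the local structure of the graph varies, and of smaller order when it does not.

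We consider four quantities, with $k\ge2$ and $\lambda>0$ fixed:
\begin{align*}
\text{(a)}\quad &\max_{A\text{ stable}}\ \sum_{v\in A}w_v, &
\text{(b)}\quad &\max_{\sigma\in[k]^n}\ \sum_{uv\in E(G)}w_{uv}\one\{\sigma_u\ne\sigma_v\},\\
\text{(c)}\quad &\max_{\sigma\in\{\pm1\}^n}\ \sum_{uv\in E(G)}w_{uv}\sigma_u\sigma_v, &
\text{(d)}\quad &\log\sum_{A\text{ stable}}\lambda^{|A|}.
\end{align*}
In (a)--(c) the weights are independent of each other and of $G$. Their common law $\nu$ has finite variance, and has a density that is positive on an open interval $I$ and zero elsewhere. In (a) and (b) the left end of $I$ is $0$, and in (c) the density is even. So uniform weights on $[0,1]$ and exponential weights are allowed in (a) and (b), and Gaussian weights in (c). Here is our main result.

\begin{theorem}\label{thm:clt}
Fix any $d>0$, and let $X$ be one of the quantities (a)--(d) for $\G{n}{d/n}$. Then $\Var(X)/n$ converges to a constant $\varsigma^2>0$, and
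\[
\frac{X-\Exp X}{\sqrt n}\longrightarrow N(0,\varsigma^2)\quad\text{in distribution.}
\]
\end{theorem}

Taking $\lambda=1$ in (d), the number of stable sets of $\G{n}{d/n}$ is asymptotically log-normal for every $d$. The proof does not describe the solutions. We first show that the fluctuations of $X$ are determined, up to $o(\sqrt n)$, by the numbers of small trees in the graph. We then show that $X$ responds linearly to these numbers, by playing convexity in the weights against a concavity that comes from interpolation. The first step applies to every Lipschitz parameter, and so to $\alpha_c^t$ for any $t=t(n)$.

\begin{proposition}\label{prop:local}
For all $d,\delta>0$ there is a finite set $\mathcal H$ of forests such that the following holds for large $n$. For every Lipschitz parameter $f$, some affine function $L$ of the numbers of copies of members of $\mathcal H$ satisfies $\Exp(f-L)^2\le\delta n$ in $\G{n}{d/n}$.
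\end{proposition}

In a regular graph the numbers of small trees are essentially fixed. This suggests a negative answer to the second question, which we confirm.

\begin{theorem}\label{thm:regular}
Fix $d\ge3$. There are $C,c>0$ such that, for every Lipschitz parameter $f$ and all $x\ge0$,
\[
\Pr\left(|f(\Greg)-\Exp f(\Greg)|\ge x\sqrt{n/\log n}\right)\le Ce^{-cx}.
\]
In particular, $\Var f(\Greg)=O(n/\log n)$.
\end{theorem}

For very large $d$, Ding, Sly and Sun~\cite{DSS16} proved that $\alpha(\Greg)$ has bounded fluctuations. We know of no earlier variance bound $o(n)$ for the stability number, maximum cut or minimum bisection of a random cubic graph.

\paragraph{Further remarks:}
\begin{itemize}
\itemsep0pt
\item[$\star$] We do not prove a central limit theorem for the unweighted stability number $\alpha(\G{n}{d/n})$. Proposition~\ref{prop:local} applies to it, but cannot imply normality on its own, as the parameter $|e(G)-dn/2|$ shows.
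\item[$\star$] The interpolation method is due to Guerra and Toninelli~\cite{GuTo02} and, for sparse graphs, to Franz and Leone~\cite{FrLe03}; see also~\cite{BGT13}. Salez~\cite{Sal16} used it to prove concavity in the degree distribution. Deducing differentiability from convexity and a one-sided bound is familiar in spin glass theory~\cite{Pan08}. The new step here is to set aside a subcritical subgraph, which lets the interpolation carry arbitrary local perturbations.
\item[$\star$] The orthogonal expansion in Section~\ref{sec:clt} is of the kind developed by Janson~\cite{Jan94}. Its use together with an influence bound and symmetry follows Friedgut~\cite{Fri99}.
\item[$\star$] Gaining a logarithm by showing that low degrees carry little variance goes back to Talagrand~\cite{Tal94} and to Benjamini, Kalai and Schramm~\cite{BKS03}; see~\cite{Cha14}. The special role of short cycles in random regular graphs is well known from small subgraph conditioning~\cite{Wor99}.
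\end{itemize}

\paragraph{Plan of the paper.}
Section~\ref{sec:local} proves a law of large numbers for local averages of the solution. Section~\ref{sec:clt} combines it with an orthogonal expansion to give Theorem~\ref{thm:clt} and Proposition~\ref{prop:local}. Section~\ref{sec:regular} proves Theorem~\ref{thm:regular} and can be read independently. Three routine lemmas are proved in the appendix.

\section{Local averages of the solution}\label{sec:local}

In this section and the next, $p=d/n$, $G=\G{n}{p}$, and $X$ is one of (a)--(d). The objects that carry weights are called {\it sites}: they are the vertices in (a) and (d), and the edges in (b) and (c). In case (d) we write $X=\log\sum_A\exp(\sum_{v\in A}w_v)$, where every $w_v$ equals $\log\lambda$.

Thus $X$ is defined for arbitrary real weights, and also for multigraphs. It is additive over components, convex in $w$, and $1$-Lipschitz in each weight. Deleting a site $s$ changes it by at most $1+|w_s|$. In (a) and (d), deleting an edge $uv$ changes it by at most $1+|w_u|$. Almost surely $X$ is differentiable at the random point $w$, and we put
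\[
m_s=\partial X/\partial w_s\in[-1,1].
\]
In (a), for example, $m_v$ indicates whether $v$ belongs to the optimal stable set.

A {\it test function} on a graph $F$ is a product $\psi=\prod_s\psi_s(w_s)$ over the sites of $F$, with each $\psi_s$ bounded and measurable. An {\it embedding} is an injective homomorphism, and $(n)_r=n(n-1)\cdots(n-r+1)$. The next result is all that we need later from this section.

\begin{proposition}\label{prop:lln}
Let $F$ be a forest with $r$ vertices, $o$ a site of $F$ and $\psi$ a test function on $F$. Then
\[
Y_n=\frac1{(n)_r\,p^{e(F)}}\sum_{\iota}\psi(w\circ\iota)\,m_{\iota(o)}
\]
converges in $L^2$ to a constant $y(F,o,\psi)$. The sum is over all embeddings $\iota$ of $F$ in $G$.
\end{proposition}

\subsection{A concavity estimate}

The following standard positivity property is proved in the appendix.

\begin{lemma}\label{lem:psd}
There are constants $\kappa$ and $C$ with the following property. For every weighted loopless multigraph there is a positive semidefinite matrix $K$ such that, for $u\ne v$, adding an edge $uv$ changes $X$ by $\kappa-K_{uv}$. In (b) and (c), this change is averaged over a new weight with law $\nu$, and $|K_{uv}|\le C$. In (a) and (d), $|K_{uv}|\le1+|w_u|$.
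\end{lemma}

Put $c=\min\{d,1\}/2$. Independently colour each edge of $G$ red with probability $c/d$, and blue otherwise. The red graph, on the vertex set $[n]$, is then a subcritical $\G{n}{c/n}$. Fix an integer $R$. A {\it local direction} is a measurable rule that assigns a number $z_s\in[-1,1]$ to each site $s$, as follows. If $s$ lies in a red component with at most $R$ vertices, then $z_s$ depends only on the isomorphism type of that weighted component, rooted at $s$. Otherwise $z_s=0$. In particular, $z$ does not depend on the blue edges. Define
\[
X_h=X(G,w+hz)\qquad\text{and}\qquad\Phi_n(h)=\Exp X_h/n.
\]

\begin{lemma}\label{lem:concave}
For each local direction there is a function $\eps(h)$, tending to $0$ as $h\downarrow0$, such that the following holds for each fixed $h\in[0,1]$. Let $N=n_1+\dots+n_\ell$ and $\xi_1,\dots,\xi_\ell\in\{\pm1\}$. Suppose that $h=0$ or $\sum_i\xi_in_i=0$. Then, as $\min_in_i\to\infty$, uniformly in $\ell$,
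\[
\sum_{i=1}^\ell\frac{n_i}N\,\Phi_{n_i}(\xi_ih)\le\Phi_N(0)+h\eps(h)+o(1).
\]
\end{lemma}

\begin{proof}
Put $d'=d-c$. We may replace the blue graph by an independent $\G{n}{d'/n}$, and regard its union with the red graph as a multigraph. This alters $O(1)$ blue edges in expectation, so it changes $\Exp X_h$ by $O(1)$.

Partition $[N]$ into blocks $V_i$ of sizes $n_i$. Place an independent copy of the model on each block, with weights $w+\xi_ihz$. Up to $O(\ell)=o(N)$, the expected value of $X$ is $\sum_in_i\Phi_{n_i}(\xi_ih)$. We turn this into the unperturbed model on $[N]$ in three steps.

\paragraph{Mixing the blue edges.}
Leave the red graph and its weights unchanged. For $0\le x\le1$, let each pair $uv$ be blue independently with probability
\[
q_{uv}(x)=d'\left(\frac xN+(1-x)\sum_i\frac{\one\{u,v\in V_i\}}{n_i}\right).
\]
The derivative of $\Exp X$ in $x$ is $\sum_{u<v}q'_{uv}\,\Exp(\kappa-K_{uv})$. Here $K$ comes from Lemma~\ref{lem:psd}, applied to the current graph without the blue edge $uv$. Using the current graph itself instead costs $O(\sum_{u,v}|q'_{uv}|q_{uv})=O(\ell)$. Including the diagonal terms also costs $O(\ell)$. Since $\sum_{u,v}q'_{uv}=0$, the derivative equals
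\[
\frac{d'}2\,\Exp\left(\sum_i\frac1{n_i}\one_{V_i}^\top K\one_{V_i}-\frac1N\one^\top K\one\right)+O(\ell).
\]
The bracket is non-negative, by the convexity of the quadratic form $K$. So passing from $x=0$ to $x=1$ lowers $\Exp X$ by at most $o(N)$. The blue graph is now $\G{N}{d'/N}$.

\paragraph{Mixing the red edges.}
Give each red component the sign $\xi_i$ of its block. The blue graph is now exchangeable. Hence the conditional expectation of $X$, given the signed red graph, depends only on the isomorphism type of that graph. We compare it with a copy of $\G{N}{c/N}$ whose components receive independent uniform signs.

For each tree $T$, the number of components of $\G{m}{c/m}$ isomorphic to $T$, divided by $m$, converges in $L^1$ to a constant $\gamma_T$. Moreover, $\sum_T\gamma_Tv(T)=1$ and $\sum_T\gamma_Te(T)=c/2$, because $c<1$~\cite{ErRe60}. Suppose that $\sum_i\xi_in_i=0$. Then each of our two signed graphs has $(\gamma_T/2+o(1))N$ components of type $T$ with each sign, in the $L^1$ sense. So we can pair off isomorphic components of equal sign, leaving $o(N)$ vertices and edges in expectation. Deleting the leftover red edges and dropping the perturbation at the leftover sites changes $\Exp X$ by $o(N)$, and makes the two models isomorphic. If $h=0$, the same argument applies with the signs ignored.

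\paragraph{Removing the perturbation.}
Each red component $D$ now has weights $w_D\pm hz_D$, with an independent uniform sign. We remove the perturbation one component at a time. Only components with at most $R$ vertices matter, and these have at most $R^2$ sites. Condition on everything except $w_D$ and the sign of $D$.

In (d), the second derivative of $X$ in the direction $z_D$ is at most $R^4$. The average over the sign therefore changes by at most $R^4h^2$.

In (a)--(c), we can write $X$ as a function of the weights on $D$ in the form $\max_\pi(\pi\cdot w_D+a_\pi)$. Here $\pi$ ranges over distinct vectors with entries in $\{0,\pm1\}$, and the $a_\pi$ are fixed by the conditioning. If the largest term exceeds all others by more than $2R^2h$, then the maximiser is the same for both signs, and the average over the sign does not change. Otherwise it changes by at most $R^2h$. This second event has probability $O(\sup_a\nu([a,a+4R^2h]))$, which tends to $0$ with $h$.

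In all cases each component costs at most $h\eps(h)$, for a suitable function $\eps$. There are at most $N$ components, and the model that remains has expected value $N\Phi_N(0)+O(1)$.
\end{proof}

\subsection{From concavity to concentration}

\begin{proof}[Proof of Proposition~\ref{prop:lln}]
First apply Lemma~\ref{lem:concave} with $h=0$. Use blocks of size $n$, apart from one block whose size lies in $[n,2n)$. Letting $N\to\infty$ and then $n\to\infty$ shows that the bounded sequence $\Phi_n(0)$ has a limit $\Phi$.

Next fix $h>0$. Use $n'$ blocks of size $n$ with sign $+$, and $n$ blocks of size $n'$ with sign $-$. Letting $n$ and $n'$ tend to infinity independently, we obtain $y^+(h)-y^-(h)\le2\eps(h)$, where
\[
y^+(h)=\limsup_n\frac{\Phi_n(h)-\Phi}h\qquad\text{and}\qquad y^-(h)=\liminf_n\frac{\Phi-\Phi_n(-h)}h.
\]
Resampling one pair or one vertex weight alters $z$ at $O(R^2)$ sites. So $\Var X_h=O(n)$ for each $h$, by the Efron--Stein inequality. Convexity gives
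\[
\frac{X_0-X_{-h}}{hn}\le\frac1n\sum_sz_sm_s\le\frac{X_h-X_0}{hn}.
\]
Hence the middle term a.a.s.\ lies in $[y^-(h)-h,\,y^+(h)+h]$. It is bounded, and $h$ is arbitrary, so it converges in $L^1$ to a constant. This holds for every local direction.

Suppose now that $F$ is a tree. Let $z_s$ be the sum of $\psi(w\circ\iota)$ over the embeddings $\iota$ of $F$ in the red graph with $\iota(o)=s$. If we set $z$ to zero on red components with more than $R$ vertices, we get a constant multiple of a local direction. The red graph is subcritical, so the $L^1$ error that this causes in $n^{-1}\sum_sz_sm_s$ tends to $0$ as $R\to\infty$, uniformly in $n$. Thus the untruncated average also converges in $L^1$ to a constant. Its conditional expectation given $(G,w)$ is
\[
\left(\frac cd\right)^{e(F)}\frac1n\sum_\iota\psi(w\circ\iota)\,m_{\iota(o)},
\]
where $\iota$ now runs over all embeddings in $G$. Since $(n)_rp^{e(F)}\sim nd^{e(F)}$, it follows that $Y_n$ converges in probability to a constant.

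If $F$ is a forest, we may embed its components independently of one another, because overlapping choices change $Y_n$ by $O(1/n)$ in $L^1$. The sum then factorises. We have just dealt with the factor that contains $o$. The other factors are normalised weighted tree counts, and converge by Chebyshev's inequality.

Finally, $|Y_n|$ is at most a constant times a product of tree counts, each divided by $n$. All moments of these are bounded, so the convergence holds in $L^2$.
\end{proof}

\section{Asymptotic normality: $p=d/n$}\label{sec:clt}

In (a)--(c), fix an orthonormal basis $b_0=1,b_1,b_2,\dots$ of $L^2(\nu)$ consisting of bounded functions. In (d), only $b_0$ is used. A {\it pattern} is a non-empty graph $H$ with a label $j_s\ge0$ on each site, such that every isolated vertex is a site with a positive label. Let $x_e$ be the indicator that the pair $e$ is an edge of $G$. For a pattern placed in $[n]$, define
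\[
\chi_H=\prod_{s:\,j_s>0}b_{j_s}(w_s)\prod_{e\in E(H)}\tilde x_e,
\]
where $\tilde x_e=x_e$ if $e$ has a positive label, and $\tilde x_e=x_e-p$ otherwise.

Together with the constant function, these products form an orthogonal basis for the square-integrable functions of the weighted graph. Let $S_H$ be the sum of $\chi_H$ over all injective placements of $H$, divided by the $L^2$ norm of that sum. This norm is asymptotic to a constant multiple of $(n^{v(H)}p^{e(H)})^{1/2}$. As $X$ is invariant under relabelling,
\begin{equation}\label{eqn:expansion}
\frac{X-\Exp X}{\sqrt n}=\sum_Ha_H(n)S_H,\qquad a_H(n)=\frac{\Exp(XS_H)}{\sqrt n},
\end{equation}
where $H$ runs over the isomorphism types of patterns. The $S_H$ are orthonormal. Most of this section concerns the following lemma.

\begin{lemma}\label{lem:coeff}
The coefficients in~\eqref{eqn:expansion} have the following properties.
\begin{enumerate}
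\itemsep0pt
\item\label{itm:tight} For each $\delta>0$ there is a finite set $\mathcal H$ of patterns such that $\sum_{H\notin\mathcal H}a_H(n)^2\le\delta$ for all $n$.
\item\label{itm:cycle} If $H$ contains a cycle, then $a_H(n)\to0$.
\item\label{itm:forest} If $H$ is a forest, then $a_H(n)$ converges. The limit is $0$ unless $H$ is connected.
\end{enumerate}
Parts \ref{itm:tight} and \ref{itm:cycle} also hold, uniformly, when $X$ is any Lipschitz parameter and there are no weights.
\end{lemma}

We also need the following fact, which is proved in the appendix.

\begin{lemma}\label{lem:normal}
For any distinct tree patterns $T_1,\dots,T_j$, the vector $(S_{T_1},\dots,S_{T_j})$ converges in distribution to a standard normal vector.
\end{lemma}

These two lemmas quickly yield our results for $\G{n}{p}$.

\begin{proof}[Proof of Theorem~\ref{thm:clt} and Proposition~\ref{prop:local}]
Let $\varsigma^2=\sum_T\lim_na_T(n)^2$, summed over tree patterns. By Lemma~\ref{lem:coeff}, this is finite and $\Var(X)/n\to\varsigma^2$. Moreover, finitely many tree terms approximate~\eqref{eqn:expansion} in $L^2$ to any given accuracy when $n$ is large. Lemma~\ref{lem:normal} now gives the limit $N(0,\varsigma^2)$.

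To see that $\varsigma>0$, let $\Delta$ be the change in $X$ when the pair $12$ is switched from absent to present. The single-edge term of~\eqref{eqn:expansion} gives $\Var X\ge\binom n2p(1-p)(\Exp\Delta)^2$. We have $\Delta\le0$ in (a) and (d), and $\Delta\ge0$ in (b). In (c), convexity shows that the average of $\Delta$ over the sign of $w_{12}$ is non-negative. With probability tending to $e^{-2d}$, the vertices $1$ and $2$ have no other neighbours. On that event the mean of $\Delta$ is a non-zero constant. So $|\Exp\Delta|$ is bounded away from $0$.

For an unlabelled forest $H$, expanding $\chi_H$ shows that $S_H$ is an affine function of the counts of subgraphs of $H$. So Proposition~\ref{prop:local} follows from parts \ref{itm:tight} and \ref{itm:cycle}.
\end{proof}

Let $F$ be a graph on a fixed finite set $W\subseteq[n]$. We write $\Exp_F$ for expectation conditional on $E(F)\subseteq E(G)$. If $S=S_H$, we write $S^W$ for the corresponding quantity in $G-W$. If $S=1$, we put $S^W=1$. The next lemma is also proved in the appendix.

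\begin{lemma}\label{lem:insensitive}
If $H$ is a forest pattern and $F$ is any graph on $W$, then $\Exp_F(S_H-S_H^W)^2=O(1/n)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:coeff}]
We treat the three parts in order.

\paragraph{Truncating the expansion.}
The independent coordinates of the model are the vertex weights and the states of the pairs. Let $|H|$ be the number of coordinates on which $\chi_H$ depends. By orthogonality, $n\sum_H|H|a_H^2$ is the sum, over all coordinates, of the expected variance of $X$ in that coordinate. A pair contributes $O(p)$ and a vertex contributes $O(1)$. Hence $\sum_{|H|>J}a_H^2=O(1/J)$.

As a function of one weight, $X$ is $1$-Lipschitz. Since $\nu$ has finite variance, the $1$-Lipschitz functions of mean zero form a compact subset of $L^2(\nu)$. Their projections on the span of $\{b_j:j>M\}$ therefore have squared norm at most some $\delta_M$, where $\delta_M\to0$ as $M\to\infty$. The expected number of sites is $O(n)$, so the patterns with a label above $M$ contribute $O(\delta_M)$ to $\sum_Ha_H^2$. This proves \ref{itm:tight}.

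\paragraph{A formula for the coefficients.}
Let $H_1$ be a component of $H$, with $r$ vertices and $a$ edges, and place it on $W=[r]$. Put $S=S_{H-H_1}$, or $S=1$ if $H=H_1$. By symmetry, there is a constant $c_H$ such that
\[
a_H(n)=(c_H+o(1))\,n^{(r-1)/2}p^{-a/2}\,\Exp(X\chi_{H_1}S^W).
\]
Let $X^0$ be the value of $X$ after deleting all sites contained in $W$, and put $\Gamma=X-X^0$. For a Lipschitz parameter, delete the edges inside $W$ instead. Both $X^0$ and $S^W$ are independent of the coordinates inside $W$, and $\Exp\chi_{H_1}=0$. So we may replace $X$ by $\Gamma$. Expanding the factors $x_e-p$ gives
\begin{equation}\label{eqn:coeff}
a_H(n)=(c_H+o(1))\,n^{(r-1)/2}p^{a/2}\sum_F(-1)^{a-e(F)}\,\Exp_F(\Gamma\psi S^W).
\end{equation}
Here $F$ runs over the spanning subgraphs of $H_1$ that contain every positively labelled edge, and $\psi=\prod_sb_{j_s}(w_s)$.

We have $|\Gamma|\le\sum_s(1+|w_s|)$, summed over the sites in $W$. This bound is independent of $S^W$, so each expectation in~\eqref{eqn:coeff} is $O(1)$. If $H$ contains a cycle, we can choose $H_1$ with $a\ge r$. Then $a_H(n)=O(n^{-1/2})$, which proves \ref{itm:cycle}.

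If $H$ is a forest, then $a=r-1$, and the factor in front of the sum in~\eqref{eqn:coeff} converges. So \ref{itm:forest} follows if we show, for every forest $F$ on $W$, that
\begin{equation}\label{eqn:goal}
\Exp_F(\Gamma\psi S^W)\text{ converges, and the limit is $0$ if $\Exp S=0$.}
\end{equation}
Proposition~\ref{prop:lln} gives such a statement for the derivatives of $X$. Indeed, take any forest $F$, site $o$ of $F$ and test function $\psi'$, and let $Y_n$ be the corresponding average. Since $S$ is invariant under relabelling and $\Exp S^2=1$,
\begin{equation}\label{eqn:palm}
\Exp_F(m_o\psi'S)=\Exp(Y_nS)\longrightarrow y(F,o,\psi')\,\Exp S.
\end{equation}
By Lemma~\ref{lem:insensitive}, the same limit holds with $S^W$ in place of $S$. It remains to integrate~\eqref{eqn:palm}.

\paragraph{Integrating in cases (a)--(c).}
Let $X(u)$ be the value of $X$ when the weights of the sites of $F$ are set to the vector $u$. Define
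\[
g_n(u)=\Exp_F\big((X(u)-X(0))S^W\big).
\]
These functions vanish at $0$ and are $1$-Lipschitz in each coordinate. Let $g$ be a locally uniform limit along a subsequence. Along that subsequence, $\partial_og_n\to\partial_og$ in the weak-$*$ topology of $L^\infty$. Since $\nu$ has a density, \eqref{eqn:palm} gives
\[
\int\psi'\,\partial_og\;\prod_s\mathrm d\nu(u_s)=y(F,o,\psi')\,\Exp S
\]
for every $o$ and $\psi'$. The density is positive on $I$, so these integrals determine the gradient of $g$ almost everywhere on $\prod_sI$. The origin lies in the closure of this convex set, so they determine $g$ there. Thus $g_n$ converges on $\prod_sI$, and the limit is $0$ if $\Exp S=0$.

In (a) we have $X(0)=X^0$. In (b) and (c) the same is true unless $G[W]$ has an edge outside $F$, and that event contributes $O(1/n)$. Therefore
\[
\Exp_F(\Gamma\psi S^W)=\int\psi\,g_n\,\prod_s\mathrm d\nu(u_s)+o(1),
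\]
and~\eqref{eqn:goal} follows by dominated convergence.

\paragraph{Integrating in case (d).}
Here $\psi=1$ and the weights do not vary. We use pendant leaves to vary them. Let $Z(u)$ be the partition function in which each $v\in W$ has activity $u_v$ in place of $\lambda$. Let $m_o(u)$ be the corresponding probability that $o$ is occupied. Then
\[
\frac{Z(u)}{Z(0)}=\sum_{A\subseteq W}\rho_A\prod_{v\in A}u_v,\qquad\text{where }\rho_\emptyset=1\text{ and }0\le\rho_A\le1.
\]
Every polynomial of this form has real part at least $1/2$ on one fixed bounded convex complex neighbourhood of $[0,\lambda]^W$. On that neighbourhood, the functions
\[
g_n(u)=\Exp_F\big(S^W\log(Z(u)/Z(0))\big)
\]
are holomorphic and uniformly bounded. They satisfy $g_n(0)=0$ and $g_n(\lambda,\dots,\lambda)=\Exp_F(\Gamma S^W)$, and also $u_o\partial_og_n(u)=\Exp_F(m_o(u)S^W)$.

Let $\Lambda=\{\lambda(1+\lambda)^{-i}:i\ge0\}$. We claim that, for each $u\in\Lambda^W$,
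\begin{equation}\label{eqn:leaves}
\Exp_F(m_o(u)S)\text{ converges to a constant multiple of }\Exp S.
\end{equation}
This suffices. The set $\Lambda$ accumulates at $0$, so a holomorphic function is determined by its values on $\Lambda^W$. By Montel's theorem, Lemma~\ref{lem:insensitive} and~\eqref{eqn:leaves}, the sequence $g_n$ then has exactly one subsequential limit. That limit is $0$ if $\Exp S=0$, which gives~\eqref{eqn:goal}.

To prove the claim, write $u_v=\lambda(1+\lambda)^{-i_v}$. Form a forest $F^+$ by attaching $i_v$ new leaves to each $v\in W$, and let $U$ be the set of these leaves. Let $B$ count the edges of $G$ from $U$ to $[n]\setminus(W\cup U)$. For fixed $j$,
\[
\Exp_{F^+}\left(m_oS\binom Bj\right)=p^j\sum_{Q}\Exp_{F^+\cup Q}(m_oS),
\]
where $Q$ runs over the sets of $j$ pairs between $U$ and $[n]\setminus(W\cup U)$. If the outer ends of the pairs in $Q$ are distinct, then $F^+\cup Q$ is a forest. There are finitely many types of such $Q$, each occurring asymptotically a constant multiple of $n^j$ times, and~\eqref{eqn:palm} applies to each. The other $O(n^{j-1})$ terms are bounded, by Lemma~\ref{lem:insensitive}. So the displayed expression converges to a constant multiple of $\Exp S$.

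By the Bonferroni inequalities, $\one\{B=0\}$ differs from $\sum_{j<J}(-1)^j\binom Bj$ by at most $\binom BJ$. Since $B$ is independent of $S^{W\cup U}$, Lemma~\ref{lem:insensitive} gives
\[
\limsup_n\,\Exp_{F^+}\left(|S|\binom BJ\right)\le\frac{(d|U|)^J}{J!}.
\]
Letting $J\to\infty$, we see that $\Exp_{F^+}(m_oS\one\{B=0\})$ also converges to a constant multiple of $\Exp S$.

Up to an event of probability $O(1/n)$, the condition $B=0$ says that the vertices of $U$ are leaves of $G$. Its probability tends to $e^{-d|U|}$. When they are leaves, summing over their states shows that $m_o$ equals $m_o(u)$ computed in $G-U$. The conditional law of $G-U$ is the same as when we condition on $F$ and on $U$ being isolated. Under either conditioning, we may replace $S$ by $S^{W\cup U}$. Thus
\[
\Exp_F\big(m_o(u)S\mid\text{the vertices of $U$ are isolated}\big)
\]
converges to a constant multiple of $\Exp S$.

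Finally, let $M$ be the number of isolated vertices outside $W$. Averaging over the choice of $U$, the last expression equals $\Exp_F\big(m_o(u)S\,(M)_{|U|}\big)/\Exp_F(M)_{|U|}$. As $M/n\to e^{-d}$ in probability, this is $\Exp_F(m_o(u)S)+o(1)$. This proves~\eqref{eqn:leaves} and completes the proof.
\end{proof}

\section{Random regular graphs}\label{sec:regular}

We work in the configuration model, cf.~\cite{Wor99}. Put $N=dn$, and let $\pi$ be a uniform bijection from $[N]$ to the set $[n]\times[d]$ of half-edges. Pairing $\pi(2i-1)$ with $\pi(2i)$ for each $i$ gives a multigraph $G(\pi)$. It is simple with probability bounded away from $0$, and given this it is distributed as $\Greg$.

Let $\tau$ be an independent uniform transposition of $[N]$, and write $\nabla g=g(\pi\tau)-g(\pi)$. Put $J=\lfloor\frac18\log_dn\rfloor$. The key step is an improved Poincar\'e inequality for functions of the unlabelled graph.

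\begin{lemma}\label{lem:poincare}
There is an event $\mathcal B$, determined by $(\pi,\tau)$ and of probability $O(n^{-1/2})$, with the following property. If $g(\pi)$ depends only on the isomorphism type of $G(\pi)$, then
\[
\Var g\le\frac NJ\,\Exp(\nabla g)^2+N\,\Exp\big((\nabla g)^2\one_{\mathcal B}\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Evaluate $f$ on the simple graph underlying $G(\pi)$, so that $|\nabla f|\le4$. Put $M(\theta)=\Exp e^{\theta(f-\Exp f)}$. The usual switching martingale gives $M(\theta)\le e^{O(\theta^2n)}$. Hence $M(2\theta)\le n^{1/4}$ whenever $|\theta|\le c\sqrt{(\log n)/n}$, provided $c$ is small enough.

For such $\theta$, apply Lemma~\ref{lem:poincare} to $g=e^{\theta(f-\Exp f)/2}$. We have $(\nabla g)^2=O(\theta^2g^2)$. By the Cauchy--Schwarz inequality, and since $M(\theta)\ge1$,
\[
\Exp(g^2\one_{\mathcal B})\le\sqrt{M(2\theta)\Pr(\mathcal B)}=O(n^{-1/8})M(\theta).
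\]
It follows that $M(\theta)-M(\theta/2)^2\le K\theta^2M(\theta)$ for some $K=O(n/\log n)$.

Decrease $c$ so that $K\theta^2\le1/2$ throughout our range. Iterating in the standard way~\cite{AiSt94}, and using $M(2^{-i}\theta)^{2^i}\to1$, we obtain
\[
M(\theta)\le\prod_{i\ge0}(1-4^{-i}K\theta^2)^{-2^i}\le e^{4K\theta^2}\le e^2.
\]
Markov's inequality gives the required tail bound in the configuration model. Conditioning on simplicity multiplies probabilities by $O(1)$, and so moves the mean by $O(\sqrt{n/\log n})$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poincare}]
We use two facts about functions on the symmetric group of degree $N$. Their space splits orthogonally into isotypic components, indexed by the partitions $\mu$ of $N$.

First, the components with $\mu_1\ge N-J$ together form the space $\mathcal V$ spanned by the indicators
\begin{equation}\label{eqn:indicator}
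\one\{\pi(a_1)=h_1,\dots,\pi(a_j)=h_j\},\qquad j\le J.
\end{equation}
This is a consequence of Young's rule; see~\cite{EFP11}.

Second, averaging over $\tau$ acts on the component $\mu$ as multiplication by
\[
\binom N2^{-1}\sum_i\left(\binom{\mu_i}2-(i-1)\mu_i\right)\le\frac{\mu_1-1}{N-1}\le1-\frac{N-\mu_1}N;
\]
see~\cite{DiSh81}.

Let $g_0$ be the orthogonal projection of $g$ on $\mathcal V$. The two facts give
\begin{equation}\label{eqn:split}
\Var g\le\frac NJ\,\Exp(\nabla g)^2+N\,\Exp(\nabla g_0)^2\qquad\text{and}\qquad\Exp(\nabla g_0)^2=\Exp(\nabla g\,\nabla g_0).
\end{equation}
We shall find an event $\mathcal B$ outside which $\nabla g_0=0$. The Cauchy--Schwarz inequality then gives $\Exp(\nabla g_0)^2\le\Exp((\nabla g)^2\one_{\mathcal B})$, and the lemma follows from~\eqref{eqn:split}.

\paragraph{The projection is local.}
The {\it $J$-ball} of a vertex is the rooted submultigraph induced by the vertices within distance $J$ of it. We claim that $g_0$ depends only on the multiset of isomorphism types of $J$-balls.

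The function $g$ is invariant under the permutations of half-edges that preserve their partition into vertices. It is also invariant under the permutations of $[N]$ that preserve its partition into pairs. These operations preserve $\mathcal V$, so $g_0$ is invariant under them too. Hence $g_0$ is a linear combination of the averages of the indicators~\eqref{eqn:indicator} over these permutations.

Each such average is proportional to a count of $j$-tuples of distinct half-edges. The count prescribes exactly which entries share a vertex and exactly which are paired. By inclusion--exclusion, it is a fixed linear combination of counts that impose only positive conditions: certain entries are equal, share a vertex, or are paired. Each of these counts factorises over the connected components of its set of conditions. A factor is a sum, over the vertex $v$ that carries its first entry, of a number determined by the $J$-ball of $v$. This proves the claim.

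\paragraph{The exceptional event.}
Let $Z$ be the set of ends of the edges that occupy the two transposed positions. It has at most four vertices, and it is the same for $G(\pi)$ and $G(\pi\tau)$. Let $\mathcal B$ be the event that, in one of these multigraphs, the $2J$-ball of some vertex of $Z$ is not a tree.

Each of the four ends is a uniform vertex, independent of the multigraph under consideration. Exploring its $2J$-ball reveals $O(d^{2J})$ pairs, and each closes a cycle with probability $O(d^{2J}/n)$. So $\Pr(\mathcal B)=O(d^{4J}/n)=O(n^{-1/2})$.

Suppose that $\mathcal B$ does not occur. Every altered edge has both ends in $Z$, so distances to $Z$ agree in the two multigraphs. A vertex at distance greater than $J$ from $Z$ has the same $J$-ball in both. Any other vertex has, in both, the $d$-regular tree of depth $J$ as its $J$-ball. By the claim, $\nabla g_0=0$, as required.
\end{proof}

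\appendix

\section{Proofs of auxiliary lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:psd}]
In (a), put $c_u=X(G)-X(G-u)$, so that $0\le c_u\le|w_u|$. Since $X(G+uv)=\max\{X(G-u),X(G-v)\}$, we may take $\kappa=0$ and
\[
K_{uv}=\min\{c_u,c_v\}=\int_0^\infty\one\{c_u>x\}\one\{c_v>x\}\,\mathrm dx.
\]

In the remaining cases we use that entrywise powers of a positive semidefinite matrix are positive semidefinite. In (d), let $\sigma$ be the indicator vector of a stable set, and let $\langle\cdot\rangle$ denote the Gibbs average. Take $\kappa=0$ and
\[
K_{uv}=-\log(1-\langle\sigma_u\sigma_v\rangle)=\sum_{j\ge1}\frac{\langle\sigma_u\sigma_v\rangle^j}j\le\log(1+e^{w_u}).
\]

In (b) and (c), $X$ is the limit of $\beta^{-1}\log Z_\beta$ as $\beta\to\infty$, where $Z_\beta$ is the partition function at inverse temperature $\beta$. Let $\langle\cdot\rangle_\beta$ be the corresponding Gibbs average, and let $x>0$. In (b), a new edge of weight $x$ changes $X$ by
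\[
x-\lim_{\beta\to\infty}\frac1\beta\sum_{j\ge1}\frac{(1-e^{-\beta x})^j}j\,\langle\one\{\sigma_u=\sigma_v\}\rangle_\beta^j.
\]
In (c), the average of the changes for the weights $x$ and $-x$ is
\[
x-\lim_{\beta\to\infty}\frac1{2\beta}\sum_{j\ge1}\frac{(\tanh\beta x)^{2j}}j\,\langle\sigma_u\sigma_v\rangle_\beta^{2j}.
\]
Both limits equal $x$ when $u=v$. In each case they form a positive semidefinite matrix with entries in $[0,x]$. Averaging over $x=|w|$, where $w$ has law $\nu$, gives the result with $\kappa=\Exp|w|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:normal}]
The variables are centred and orthonormal, so it is enough to show that their joint cumulants of each order $i\ge3$ tend to $0$. Expand such a cumulant over $i$-tuples of placed trees, and let $U$ be the union of a tuple. The term vanishes if $U$ is disconnected, by independence. Otherwise it is $O(p^{e(U)})$, because every positive integer moment of $|\tilde x_e|$ is $O(p)$.

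Each type of connected union arises from $O(n^{v(U)})$ tuples, and $v(U)\le e(U)+1$. So the terms sum to $O(n)$. Each of the $i$ normalising factors is $\Theta(\sqrt n)$, and hence the cumulant is $O(n^{1-i/2})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:insensitive}]
The normalisations of $S_H$ and $S_H^W$ differ by a factor $1+O(1/n)$. So it suffices to bound the contribution of the placements of $H$ that meet $W$. Divide these into boundedly many classes, according to which vertices of $H$ are sent to which elements of $W$.

Consider a class in which $u\ge1$ vertices are sent to $W$ and $a$ edges are sent to $F$. As $H$ is a forest, $a\le u-1$. Under $\Exp_F$, these $a$ edges contribute a common bounded factor. What remains is a sum of $O(n^{v(H)-u})$ members of the orthogonal basis. Each member occurs $O(1)$ times and has squared norm $O(p^{e(H)-a})$. After normalisation, the squared norm of the class is therefore $O(n^{-u}p^{-a})=O(1/n)$.
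\end{proof}

\end{document}
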